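\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\po}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\Abf}{\mathbf{A}}
\newcommand{\abf}{\mathbf{a}}
\newcommand{\bbf}{\mathbf{b}}
\newcommand{\sbf}{\mathbf{s}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\loc}{\mathrm{loc}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Planar Shock Layers in the Vanishing Viscosity Limit]
{Planar Shock Layers and the Vanishing Viscosity Limit\\ for Multidimensional Conservation Laws}
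\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{scalar conservation law, vanishing viscosity, viscous shock, entropy dissipation, blow-up}
\subjclass[2020]{Primary: 35L65, 35B25; Secondary: 35L67, 35B53, 35C07}

\begin{abstract}
We prove that, in the vanishing viscosity limit of a scalar conservation law with a smooth flux of finite type, all the entropy is dissipated inside planar viscous shock profiles. This holds in every space dimension and for arbitrary bounded solutions. Nothing is assumed about the inviscid limit, and shocks whose strength tends to zero with the viscosity are included. For solutions of bounded variation we obtain the conclusion for every smooth flux. The proof combines an anisotropic blow-up of the kinetic equation with a Liouville theorem for solutions that do not cross their own translates.
\end{abstract}

\maketitle

\section{Introduction}\label{S:1}

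We study smooth solutions of the viscous conservation law
\begin{equation}\label{e1.1}
\po_tu+\nabla_x\cdot\Abf(u)=\ve\Delta_xu,\qquad |u|\le M,\qquad (t,x)\in\Om,
\end{equation}
where $\Om\subset\R\times\R^d$ is open, $\Abf\in C^\infty(\R;\R^d)$, $M$ is fixed and $0<\ve\le1$. No initial or boundary condition is imposed. We write $N=d+1$, $y=(t,x)$ and $\abf(v)=(1,\Abf'(v))\in\R^N$.

The viscous dissipation of $u$ is the measure
$$
\mu^\ve:=\ve|\nabla_xu|^2\,dx\,dt .
$$
It is locally bounded uniformly in $\ve$. If a sequence of solutions converges in $L^1_\loc$ as $\ve\to0$, then $\mu^\ve$ converges to the dissipation of the entropy $u^2/2$ in the limiting entropy solution, which in general is not zero. The classical explanation is that the solution develops thin layers, in each of which it is close to a planar travelling wave. Our purpose is to prove that this explanation accounts for all of the dissipation, for every bounded solution.

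We assume that the flux is of finite type: for some integer $k$,
\begin{equation}\label{e1.2}
\operatorname{span}\{\Abf''(v),\dots,\Abf^{(k+1)}(v)\}=\R^d\qquad\text{for all }v\in\R.
\end{equation}
Equivalently, $\abf(v),\dots,\abf^{(k)}(v)$ span $\R^N$. The basic example is the multidimensional Burgers flux
$$
\Abf(u)=\Big(\frac{u^2}2,\dots,\frac{u^{d+1}}{d+1}\Big),
$$
for which $k=d$. Some nonlinearity is necessary. If $\Abf=0$, there are no shock profiles, and yet the dissipation of $e^{-t}\sin(x_1/\sqrt\ve)$ does not tend to zero.

\subsection{Definitions and Main Theorems}\label{SS:1.1}

\begin{definition}[Viscous shock]\label{D:1.1}
A viscous shock is a solution on $\R^N$ of the differential equation in \eqref{e1.1} of the form
$$
V(t,x)=U\Big(\frac{e\cdot x-\sigma t}{\ve}\Big),\qquad |e|=1,
$$
where $U$ is bounded and $U'>0$. Its end states are $u^\pm=U(\pm\infty)$ and its strength is $[V]=u^+-u^-$. Its velocity is $\sbf=(\Abf(u^+)-\Abf(u^-))/[V]$, so that $\sigma=e\cdot\sbf$.
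\end{definition}

Weak shocks are wide, so closeness to a viscous shock has to be measured in the units of the shock itself.

\begin{definition}[Layer point]\label{D:1.2}
Let $u$ solve \eqref{e1.1} and let $\delta>0$. We call $y=(t,x)\in\Om$ a $\delta$-layer point of $u$ if there are a viscous shock $V$ and a radius $\rho$ such that, with
$$
L:=\frac{[V]}{|\nabla_xV(y)|},\qquad d_V:=\frac{|u-V|+L|\nabla_xu-\nabla_xV|}{[V]},
$$
the following hold:
\begin{enumerate}
\item[(i)] $\rho>L/\delta$ and $|V(t,x\pm\rho e)-u^\pm|<\delta[V]$;
\item[(ii)] $d_V(y)<\delta$;
\item[(iii)] the cylinder $Q=\{(t',x'):|t'-t|\le\rho^2/\ve,\ |x'-x-(t'-t)\sbf|\le\rho\}$ lies in $\Om$, and
$$
\int_Q\min\{1,d_V\}\,dx'\,dt'<\delta\,L^{d+2}/\ve .
$$
\end{enumerate}
The open set of these points is denoted by $\cL_\delta(u)$.
\end{definition}

Thus, near a layer point, $u$ follows a whole profile from one end state to the other, over many widths $L$ and many diffusion times $L^2/\ve$.

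\begin{theorem}\label{T:1.1}
Assume \eqref{e1.2}. For every compact $K\subset\Om$ and every $\delta>0$,
$$
\lim_{\ve\to0}\ \sup_u\ \mu^\ve\big(K\setminus\cL_\delta(u)\big)=0,
$$
where the supremum is taken over all solutions of \eqref{e1.1}.
\end{theorem}

In particular, if $u^\ve\to u$ in $L^1_\loc$, then for every smooth entropy pair $(\eta,q)$ and every $\delta>0$,
$$
-\po_t\eta(u)-\nabla_x\cdot q(u)=\lim_{\ve\to0}\eta''(u^\ve)\,1_{\cL_\delta(u^\ve)}\,\mu^\ve
$$
in the sense of distributions. For layers of width comparable to $\ve$ the approximation holds with all derivatives, and \eqref{e1.2} is needed only through the compactness it implies.

\begin{theorem}\label{T:1.2}
Let $\Abf$ be any smooth flux, and let $(u^\ve)$ be solutions of \eqref{e1.1} forming a precompact set in $L^1_\loc(\Om)$. Given a compact $K\subset\Om$, an integer $j\ge0$ and $\delta>0$, let $Z^\ve$ be the set of $y\in K$ such that
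$$
\|(u^\ve-V)(y+\ve\,\cdot)\|_{C^j(B_{1/\delta})}\ge\delta\qquad\text{for every viscous shock }V.
$$
Then $\mu^\ve(Z^\ve\cap\{\ve|\nabla_xu^\ve|\ge\gamma\})\to0$ for every $\gamma>0$. If moreover $\nabla_xu^\ve$ is bounded in $L^1_\loc(\Om)$, as happens for the Cauchy problem with $BV$ data, then $\mu^\ve(Z^\ve)\to0$.
\end{theorem}

Both theorems are proved in Section~\ref{S:5}.

\subsection{Earlier works and overview}\label{SS:1.2}

Kruzhkov \cite{Kr} proved that the viscous solutions of the Cauchy problem converge in $L^1_\loc$. Their structure at the viscous scale has been studied mostly under hypotheses on the limit. Goodman and Xin \cite{GX} justified the inner expansion for one-dimensional systems when the limit is piecewise smooth with weak, noninteracting shocks. Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ} did so for a smooth curved shock front in several dimensions. For scalar equations on the line, Bressan and Donadello \cite{BD} treated the merging of two shocks, and Chaturvedi and Graham \cite{CG} the formation of a shock. The stability of a single planar scalar front is studied in \cite{Go,HZ}. In statistical theories, such as that of E and Vanden Eijnden \cite{EV}, the dissipative anomaly is computed by inserting the travelling wave at each shock. As far as we know, for $d\ge2$ this picture had not been justified for general solutions, even with $BV$ data.

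There is a parallel question for the inviscid equation. De~Lellis, Otto and Westdickenberg \cite{DOW} proved that a bounded entropy solution of a genuinely nonlinear law has a rectifiable jump set, and left open whether the entropy dissipation is concentrated on it. In one dimension this was proved by De~Lellis and Rivi\`ere \cite{DR} and, for general fluxes, by Bianchini and Marconi \cite{BM}. In several dimensions Silvestre \cite{Si} proved continuity outside the jump set.

Theorem~\ref{T:1.1} settles the viscous form of this concentration question in every dimension. It does not decide the inviscid one, because layers of vanishing strength might accumulate away from the jump set. It also does not say that the layers are parallel to the shocks of the limit; in this generality they need not be (Remark~\ref{R:5.1}).

The strategy of blowing up the kinetic formulation \cite{LPT,CP}, obtaining compactness by velocity averaging and classifying the limits is due to Vasseur \cite{Va}, and was developed in \cite{DOW}. That the $L^1$ distance of two viscous solutions decreases strictly when they cross is the basis of the stability theorem of Freist\"uhler and Serre \cite{FS}. We apply this fact to $u$ and its small translates. The total decrease is then small, although the total dissipation is not, so $u$ can hardly cross its translates where it dissipates. Two further points are needed. First, the decrease, averaged over translations, is a quadratic expression in kinetic quantities that passes to the limit even when the rescaled diffusion degenerates. Second, the unknown strength and width of a layer can be selected by a maximality argument, and the resulting scales summed with a square function estimate of the kind in \cite{Do}.

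Section~\ref{S:2} contains the a priori estimates and Section~\ref{S:3} the Liouville theorem. In Section~\ref{S:4} we choose the scales and estimate the exceptional ones. In Section~\ref{S:5} we carry out the blow-up. The Appendix proves the averaging lemma in the uniform form that we use.

\section{The Kato--Kruzhkov Inequality for Translates}\label{S:2}

Fix compact sets $K\subset K_1\subset K_2\subset\Om$, each contained in the interior of the next. Constants may depend on these sets, on $\Om$, on $M$ and on $\Abf$, but not on $\ve$ or $u$. For small $r$, put
$$
\omega(r):=\sup_{|\zeta|\le r}\int_{K_2}|u(y+\zeta)-u(y)|\,dy .
$$
Let $\varrho_\sigma$ be a standard even mollifier on $\R$, supported in $[-\sigma,\sigma]$.

\begin{lemma}\label{L:2.1}
The measures $\mu^\ve$ are uniformly bounded on compact subsets of $\Om$. If \eqref{e1.2} holds, then $\omega(r)\le Cr^s$ for some $s=s(d,k)>0$.
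\end{lemma}

\begin{proof}
For the first assertion, multiply \eqref{e1.1} by $u$ and a cutoff function and integrate. For the second, apply Lemma~\ref{L:A} with $\bbf=\abf$, $D=\sqrt\ve\,\nabla_x$ and a function $\Phi$ equal to $v+\mathrm{const}$ on $[-M,M]$. Its hypothesis \eqref{eA.1} follows from Lemma~\ref{L:4.1} below with $c=0$ and $\lambda=1$.
\end{proof}

\begin{lemma}\label{L:2.2}
Let $r$ be small, let $E\subset B_r$ be measurable, and write $u_\zeta=u(\cdot+\zeta)$. Then
$$
\limsup_{\sigma\to0}\ \ve\int_E\int_{K_1}\varrho_\sigma(u_\zeta-u)\,|\nabla_xu_\zeta-\nabla_xu|^2\,dy\,d\zeta\le C|E|\,\omega(r).
$$
\end{lemma}

\begin{proof}
Let $\beta''=\varrho_\sigma$ and $\beta(0)=\beta'(0)=0$. With $f=u_\zeta-u$ and $\mathbf F=\Abf(u_\zeta)-\Abf(u)$,
$$
\ve\beta''(f)|\nabla_xf|^2=-\po_t\beta(f)-\nabla_x\cdot(\beta'(f)\mathbf F)+\ve\Delta_x\beta(f)+\beta''(f)\,\mathbf F\cdot\nabla_xf .
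$$
Integrate against a cutoff function equal to $1$ on $K_1$ and supported in $K_2$, and then over $E$. The first three terms contribute at most $C|E|\omega(r)$. The last one is bounded by $C1_{\{0<|f|\le\sigma\}}|\nabla_xf|$, whose integral tends to zero with $\sigma$.
\end{proof}

\section{A Liouville Theorem}\label{S:3}

In this section we consider the rescaled equations
\begin{equation}\label{e3.1}
\bbf(w)\cdot\nabla w=D\cdot Dw,\qquad D:=\Sigma\nabla,
\end{equation}
in the variable $z\in\R^N$. Here $\bbf:\R\to\R^N$ is smooth and $\Sigma$ is a constant $d\times N$ matrix of any rank.

Let $w$ be a smooth solution and let $\chi(z,v)=1_{w(z)>v}$. For a test function $\psi$ supported in the domain of $w$, let $h_\psi$ be the image of $\psi\,dz$ under $w$, and set
\begin{align}
p_\psi(v)&:=-\int\chi(z,v)\,D\psi\,dz,\label{e3.2}\\
m_\psi(v)&:=\int_v^\infty\!\!\int\chi(z,v')\big(\bbf(v')\cdot\nabla\psi+D\cdot D\psi\big)\,dz\,dv'.\label{e3.3}
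\end{align}
For every $\phi\in C_c(\R)$ we have
\begin{equation}\label{e3.4}
\int\phi\,p_\psi\,dv=\int\psi\,\phi(w)Dw\,dz,\qquad
\int\phi\,m_\psi\,dv=\int\psi\,\phi(w)|Dw|^2\,dz .
\end{equation}
The first identity is the chain rule. The second follows on multiplying \eqref{e3.1} by $\psi\int_{-\infty}^w\phi$. So $p_\psi$ and $m_\psi$ have compact support, $m_\psi$ is Lipschitz, and $m_\psi\ge0$ when $\psi\ge0$. We define the \emph{crossing measure} on $\R$ by
$$
\kappa_\psi:=m_\psi\,h_\psi-|p_\psi|^2\,dv .
$$

\begin{lemma}\label{L:3.1}
For $\psi\ge0$ and continuous $\phi$, with primes denoting evaluation at $z'$,
\begin{equation}\label{e3.5}
\int\phi\,d\kappa_\psi=\frac12\lim_{\sigma\to0}\iint\psi\psi'\,\phi(w)\,\varrho_\sigma(w-w')\,|Dw-Dw'|^2\,dz\,dz' .
\end{equation}
In particular $\kappa_\psi$ is nonnegative, and it increases with $\psi$.
\end{lemma}

\begin{proof}
Expand the square. By \eqref{e3.4}, the double integral equals
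$$
\iint\phi(v)\varrho_\sigma(v-v')\big[m_\psi(v)\,dv\,dh_\psi(v')+m_\psi(v')\,dv'\,dh_\psi(v)-2p_\psi(v)\cdot p_\psi(v')\,dv\,dv'\big].
$$
We may let $\sigma\to0$, because $m_\psi$ is continuous and $p_\psi\in L^2$.
\end{proof}

\begin{theorem}\label{T:3.1}
Let $w_i$ be smooth solutions of \eqref{e3.1}, with coefficients $\bbf_i$, $\Sigma_i$, on balls exhausting $\R^N$. Assume the following.
\begin{enumerate}
\item[(a)] $\bbf_i\to\bbf$ in $C^\infty_\loc$ and $\Sigma_i\to\Sigma$. For every nonempty open interval $J$, the set $\bbf(J)$ and the range of $\Sigma^T$ together span $\R^N$.
\item[(b)] $w_i\to W$ a.e., where $W:\R^N\to[-\infty,\infty]$, and $F:=1_{W>v}$ satisfies $DF\not\equiv0$ on $\R^N\times\R$.
\item[(c)] For each test function $\psi\ge0$, the functions $m^i_\psi$ are locally bounded uniformly in $i$, and $\kappa^i_\psi(\R)\to0$.
\end{enumerate}
Then there are $\nu\in\R^N$ with $|\Sigma\nu|=1$, a primitive $g$ of $\bbf\cdot\nu$, and a connected component $J$ of $\{g>0\}$, such that
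$$
W(z)=U(\nu\cdot z),\qquad U'=g(U).
$$
Here $U$ is a maximal solution with range $J$, extended by $\pm\infty$ outside its interval of existence.

If $J$ is bounded and $\phi\in C_c^\infty(\R)$ equals $1$ near $\bar J$, then, along a subsequence,
\begin{equation}\label{e3.6}
\phi(w_i)D_iw_i\to DW\qquad\text{in }L^2_\loc .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: The limit identities.}
The maps $\psi\mapsto m^i_\psi(0)$ are nonnegative measures of locally bounded mass, so we may assume that they converge. Also $\chi_i\to F$ in $L^1_\loc(\R^N\times\R)$. By \eqref{e3.3}, $m^i_\psi$ then converges locally uniformly to a function $m_\psi(v)=\langle m_v,\psi\rangle$. The $m_v$ are nonnegative Radon measures on $\R^N$, weakly continuous in $v$, and
\begin{equation}\label{e3.7}
\bbf(v)\cdot\nabla F-D\cdot DF=\po_vm .
\end{equation}
Moreover $p^i_\psi\to p_\psi=\langle DF,\psi\rangle$ in $L^2_\loc(\R)$, and $h^i_\psi\to h_\psi=-\po_v\langle F,\psi\rangle$ vaguely. Hence (c) gives
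\begin{equation}\label{e3.8}
m_\psi\,h_\psi=|p_\psi|^2\,dv\qquad\text{for all }\psi\ge0 .
\end{equation}
By \eqref{e3.8}, $DF(\cdot,v)=0$ for a.e.\ $v$ outside the open set $\{v:m_v\ne0\}$. By (b), this set therefore has a component $J$ such that $DF\not\equiv0$ on $\R^N\times J$.

\smallskip
\emph{Step 2: The level sets are translates of one another.}
Given a compact interval in $J$, choose $\psi\ge0$ with $m_\psi>0$ on it, and put $r=p_\psi/m_\psi$. On this interval $r$ is bounded and $h_\psi=|r|^2m_\psi\,dv$. Polarizing \eqref{e3.8}, we find for any other test function $\varphi\ge0$
$$
h_\varphi=\big(2r\cdot p_\varphi-|r|^2m_\varphi\big)\,dv .
$$
Multiply by $m_\varphi$ and use \eqref{e3.8} for $\varphi$. The result is $|p_\varphi-r\,m_\varphi|^2=0$. Thus $r$ does not depend on $\psi$, it belongs to $L^\infty_\loc(J;\R^d)$, and
\begin{equation}\label{e3.9}
DF=r(v)\,m,\qquad \po_vF=-|r(v)|^2m=-r(v)\cdot DF\qquad\text{on }\R^N\times J .
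\end{equation}
Let $X$ be a primitive of $r$. The second equation is a transport equation, and it yields
$$
F(z,v)=F_*(z-\Sigma^TX(v))
$$
for a function $F_*$ with values in $\{0,1\}$ and $DF_*\ne0$. By the first equation, for a.e.\ $v\in J$ the distribution $DF_*$ is $r(v)$ times a nonnegative measure. Hence there are a unit vector $e\in\R^d$, a nonzero measure $m_*\ge0$ and a positive function $g$ such that
\begin{equation}\label{e3.10}
DF_*=e\,m_*,\qquad r=e/g,\qquad m_v=g(v)\,m_*(\cdot-\Sigma^TX(v)).
\end{equation}
Both $g$ and $1/g$ are locally bounded on $J$.

\smallskip
\emph{Step 3: The level sets are hyperplanes.}
Insert \eqref{e3.10} into \eqref{e3.7}, and use $z-\Sigma^TX(v)$ as the new variable. This is legitimate because $X$ is locally Lipschitz. We obtain
$$
\bbf(v)\cdot\nabla F_*-e\cdot Dm_*=g'(v)\,m_*-g\,r\cdot Dm_* ,
$$
that is, $\bbf(v)\cdot\nabla F_*=g'(v)\,m_*$. Choose a test function $\varphi$ with $\langle m_*,\varphi\rangle=1$, and set $\nu=\langle\nabla F_*,\varphi\rangle$. Then
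$$
g'=\bbf\cdot\nu\quad\text{on }J,\qquad\Sigma\nu=e .
$$
It follows that $\nabla F_*-\nu\,m_*$ is orthogonal to $\bbf(J)$ and is annihilated by $\Sigma$. By (a) it vanishes. So $F_*$ is the indicator function of a half-space with inner normal $\nu$, and
$$
F(z,v)=1_{\nu\cdot z>Y(v)}\quad\text{for }v\in J,\qquad Y'=1/g .
$$

Extend $g$ to $\R$ as a primitive of $\bbf\cdot\nu$. Let $v_1$ be a finite endpoint of $J$, so that $m_{v_1}=0$. If $g(v_1)$ were positive, $X$ would have a finite limit at $v_1$, and \eqref{e3.10} would give $m_{v_1}\ne0$. Hence $g(v_1)=0$, and $|Y(v)|\to\infty$ as $v\to v_1$. This proves the first assertion, with $U=Y^{-1}$.

\smallskip
\emph{Step 4: Convergence of the gradients.}
Let $J$ be bounded. For $v\notin\bar J$ the function $F(\cdot,v)$ is constant, so $\po_vm=0$ there by \eqref{e3.7}. Thus $m_v=0$ for $v\notin J$. On $J$ we have $m=g\,e\cdot DF$, and $DW=g(W)e$. Therefore, by \eqref{e3.4},
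$$
\int\psi\,|\phi(w_i)D_iw_i|^2\,dz\to\int_Jm_\psi\,dv=\int\psi\,|DW|^2\,dz .
$$
By the chain rule $\phi(w_i)D_iw_i\to DW$ in the sense of distributions, and \eqref{e3.6} follows.
\end{proof}

\section{Concentration: The choice of scales}\label{S:4}

Throughout this section \eqref{e1.2} is in force and $\ve$ is small.

\begin{lemma}\label{L:4.1}
Let $|c|\le M+1$, $0<\lambda\le1$, $\zeta\in\R^N$ and $f(v)=\zeta\cdot\abf(c+\lambda v)$. Write $\|f\|$ for the norm in $L^2(-1,1)$. Then $\|f\|\ge C^{-1}\lambda^k|\zeta|$. For $|v|\le H$ and every $j\ge0$,
$$
\max_{0\le n\le k}|f^{(n)}(v)|\ge\frac{\|f\|}{C_H},\qquad|f^{(j)}(v)|\le C_{H,j}\|f\|,\qquad|f^{(k+1)}(v)|\le C_H\lambda\|f\| .
$$
If $\zeta\neq0$ and $\vartheta>0$, then $|\{v\in[-H,H]:|f(v)|\le\vartheta\|f\|\}|\le C_H\vartheta^{1/k}$.
\end{lemma}

\begin{proof}
We may assume $H\ge1$. Let $q=\max_{n\le k}|f^{(n)}|$. By \eqref{e1.2}, $q\ge C_H^{-1}\lambda^k|\zeta|$ on $[-H,H]$. Hence, for $j>k$,
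$$
|f^{(j)}|\le C_{H,j}\lambda^j|\zeta|\le C_{H,j}\lambda\,q .
$$
By Gronwall's lemma all values of $q$ on $[-H,H]$ are comparable. They are comparable to $\|f\|$ by the interpolation inequality $q(0)\le\theta\|f\|_{C^{k+1}[-1,1]}+C_\theta\|f\|$, with $\theta$ small. For the last assertion, divide $[-H,H]$ into boundedly many intervals, on each of which one derivative of order at most $k$ is bounded below by $\|f\|/C_H$ in modulus. The classical sublevel set estimate applies on each of them.
\end{proof}

\subsection{Boxes}\label{SS:4.1}

Fix $\alpha=1/(8k+8)$. A \emph{box} $\cB$ consists of a centre $y_0\in K$, an amplitude $\lambda\in2^{\Z}$ and a width $\ell\in2^{\Z}$, subject to
\begin{equation}\label{e4.1}
\lambda\le1,\qquad\tau:=\ell^2/\ve\le\ve^\alpha\lambda .
\end{equation}
Let $c$ be the point of $\lambda\Z$ with $u(y_0)-c\in[-\lambda/2,\lambda/2)$. We call $(\lambda,\ell,c)$ the \emph{class} of $\cB$. With $P(t,x)=x$, let $S$ be the positive definite symmetric matrix given by
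$$
S^2=\ell^2P^TP+\frac{\tau^2}2\int_{-1}^1\abf(c+\lambda v)\otimes\abf(c+\lambda v)\,dv .
$$
It depends only on the class. The ellipsoid $y_0+SB_1$ represents the region reached in time $\tau$ by diffusion and by transport with the velocities $\abf(v)$, $|v-c|\le\lambda$. Note that $|S|\le C\sqrt\tau\le C\ve^{\alpha/2}$. So, for fixed $R$ and small $\ve$, the set $y_0+SB_R$ lies in $K_1$.

The rescaled function
$$
w(z)=\frac{u(y_0+Sz)-c}\lambda
$$
solves \eqref{e3.1} with $\bbf(v)=\tau S^{-1}\abf(c+\lambda v)$ and $\Sigma=\ell PS^{-1}$. These coefficients satisfy
\begin{equation}\label{e4.2}
\Sigma^T\Sigma+\frac12\int_{-1}^1\bbf\otimes\bbf\,dv=I .
\end{equation}
By \eqref{e4.2} and Lemma~\ref{L:4.1}, $|\Sigma|\le1$ and $\bbf$ is bounded in $C^\infty_\loc$, uniformly over all boxes.

A spatial displacement $\ell h$, $h\in\R^d$, becomes the displacement $\Sigma^Th$ in the variable $z$, and $Dw=(\ell/\lambda)\nabla_xu$. Consequently $\mu^\ve$ becomes $\cE(\cB)|Dw|^2dz$, where
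$$
\cE(\cB):=\ve\lambda^2\ell^{-2}\det S=\lambda^2\tau^{-1}\det S .
$$

Fix $0\le\psi_0\in C_c^\infty(B_1)$ with integral $1$, and let $T(v)=\max\{-2,\min\{v,2\}\}$.

\begin{definition}[Active box]\label{D:4.1}
A box is active if
\begin{equation}\label{e4.3}
\big|\{z\in B_1:|w(z)|\le2\}\big|\ge\frac{|B_1|}2\qquad\text{and}\qquad\Big|\int T(w)\,D\psi_0\,dz\Big|\ge\frac14 .
\end{equation}
It is maximal if it is active and no active box with the same centre has a larger amplitude.
\end{definition}

\begin{lemma}\label{L:4.2}
Every $y_0\in K$ with $\nabla_xu(y_0)\ne0$ is the centre of a maximal box.
\end{lemma}

\begin{proof}
It suffices to find one active box. Keep $u$, $\ve$ and $y_0$ fixed, let $\lambda\to0$, and choose $\ell$ so that $|Dw(0)|\in(1/2,1]$. Then $\tau=O(\lambda^2)$, so \eqref{e4.1} holds. Also $|S|=O(\lambda)$, whence $\nabla w=\nabla w(0)+O(\lambda)$ on $B_1$. The definition of $S$ gives $|\nabla w(0)|^2=|Dw(0)|^2+O(\lambda^2)$. Since $|w(0)|\le1/2$, we get $|w|<2$ on $B_1$, and \eqref{e4.3} follows.
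\end{proof}

Assign one maximal box to each such point. Within each class, keep a subfamily whose centres satisfy $|S^{-1}(y-y')|\ge1$ and which cannot be enlarged. Let $\fB$ be the union of these subfamilies over all classes. For $\cB\in\fB$, put
$$
E_\cB:=(y_0+SB_1)\cap\{|u-c|\le3\lambda\}.
$$
The family $\fB$ is countable and has the following properties.
\begin{enumerate}
\item[(C1)] The sets $E_\cB$ cover $K\cap\{\nabla_xu\ne0\}$.
\item[(C2)] Within one class, the ellipsoids $y_0+SB_R$ have overlap at most $C_R$.
\item[(C3)] For fixed $(\lambda,\ell)$, the sets $E_\cB$ have overlap at most $C$.
\end{enumerate}

\subsection{Estimates for the boxes}\label{SS:4.2}

For each integer $R\ge1$, fix a test function $\psi_R$ with $1_{B_R}\le\psi_R\le1_{B_{R+1}}$, and let $\kappa_R(\cB):=\kappa_{\psi_R}(\R)$.

\begin{lemma}\label{L:4.3}
For an active box, $m_{\psi_R}\le C_{R,H}(1+\kappa_R(\cB))$ on $[-H,H]$. In particular,
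\begin{equation}\label{e4.4}
\mu^\ve(E_\cB)\le C\,\cE(\cB)\,(1+\kappa_1(\cB)).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e3.2}, $|p_{\psi_R}|\le C_R$. Since the crossing measure is nonnegative,
$$
\int_{[-2,2]}m_{\psi_R}\,dh_{\psi_R}\le\kappa_R(\cB)+C_R .
$$
By \eqref{e4.3}, $h_{\psi_R}([-2,2])\ge|B_1|/2$, so the bound holds at one point of $[-2,2]$. It extends to $[-H,H]$ because $|m_{\psi_R}'|\le C_{R,H}$ there, by \eqref{e3.3}. Finally, \eqref{e4.4} follows from \eqref{e3.4}.
\end{proof}

\begin{lemma}[Crossings are rare]\label{L:4.4}
For each $R$ and all small $\ve$,
$$
\sum_{\cB\in\fB}\cE(\cB)\,\kappa_R(\cB)\le C_R\,\ve^{\alpha s/2}.
$$
\end{lemma}

\begin{proof}
In the original variables, \eqref{e3.5} gives
\begin{multline*}
\cE(\cB)\,\kappa_R(\cB)\\
\le\frac{\lambda}{\det S}\,\liminf_{\sigma\to0}\ \ve\int_{SB_{2R+2}}\int_{y_0+SB_{R+1}}\varrho_\sigma(u_\zeta-u)\,|\nabla_xu_\zeta-\nabla_xu|^2\,dy\,d\zeta .
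\end{multline*}
By (C2) and Lemma~\ref{L:2.2},
\begin{equation}\label{e4.5}
\sum_{\cB\text{ in one class}}\cE(\cB)\,\kappa_R(\cB)\le C_R\,\lambda\,\omega\big((2R+2)|S|\big).
\end{equation}
By Lemma~\ref{L:2.1}, this is at most $C_R\lambda\tau^{s/2}$. There are at most $C/\lambda$ values of $c$, which the factor $\lambda$ exactly compensates. The remaining sums over $\ell$ and $\lambda$, restricted by \eqref{e4.1}, are geometric.
\end{proof}

We call a box \emph{slow} if $\tau>\ve^{2\alpha}\lambda$.

\begin{lemma}[Slow boxes are negligible]\label{L:4.5}
The sum of $\cE(\cB)$ over the slow boxes of $\fB$ is at most $C\ve^{1/(4k+2)}$.
\end{lemma}

\begin{proof}
By \eqref{e4.3} and Lemma~\ref{L:4.1},
$$
C^{-1}\le|\Sigma|\le\ell\,|S^{-1}|\le C\ell\,\tau^{-1}\lambda^{-k},
$$
that is, $\tau\le C\ve\lambda^{-2k}$. So a slow box has $\lambda\le\lambda_*:=C\ve^{(1-2\alpha)/(2k+1)}$. For fixed $(\lambda,\ell)$, \eqref{e4.3} and (C3) give $\sum\det S\le C\sum|E_\cB|\le C$. The sum in question is thus at most
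$$
C\sum_{\lambda\le\lambda_*}\ \sum_{\ell:\ \tau>\ve^{2\alpha}\lambda}\frac{\lambda^2}\tau\le C\lambda_*\ve^{-2\alpha}=C\ve^{1/(4k+2)}.\qedhere
$$
\end{proof}

Let $\tilde u$ be the product of $u$ and a fixed function in $C_c^\infty(\Om)$ equal to $1$ on $K_1$, and set
$$
G_r(t,x)^2:=r^{-d}\int_{|h|<r}|\tilde u(t,x+2h)-2\tilde u(t,x+h)+\tilde u(t,x)|^2\,dh .
$$
For $\Lambda>0$, let $\fB_\Lambda$ consist of the boxes $\cB\in\fB$ such that, for some integer $j\ge0$,
\begin{equation}\label{e4.6}
\big|E_\cB\cap\{G_{2^j\ell}\ge\Lambda4^j\lambda\}\big|\ge\tfrac14|SB_1| .
\end{equation}

\begin{lemma}[Packing]\label{L:4.6}
We have $\sum_{\cB\in\fB_\Lambda}\cE(\cB)\le C\Lambda^{-2}$.
\end{lemma}

\begin{proof}
Plancherel's theorem in $x$ gives $\sum_{r\in2^\Z}r^{-2}\int G_r^2\le C\int|\nabla_x\tilde u|^2$, which is at most $C/\ve$ by Lemma~\ref{L:2.1}. By \eqref{e4.6} and (C3),
\begin{align*}
\sum_{\cB\in\fB_\Lambda}\cE(\cB)
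&\le C\ve\sum_{j\ge0}\sum_\ell\ell^{-2}\int\sum_\lambda\lambda^2\,1_{\{G_{2^j\ell}\ge\Lambda4^j\lambda\}}\,dy\\
&\le\frac{C\ve}{\Lambda^2}\sum_{j\ge0}4^{-j}\sum_\ell(2^j\ell)^{-2}\int G_{2^j\ell}^2\,dy\le\frac C{\Lambda^2}.\qedhere
\end{align*}
\end{proof}

\section{Concentration: The blow-up}\label{S:5}

Choose integers $R(\ve)\to\infty$ growing so slowly that Lemma~\ref{L:4.4} applies with $R=R(\ve)$ and $R(\ve)C_{R(\ve)}\ve^{\alpha s/2}\to0$. Call $\cB\in\fB$ \emph{regular} if it is not slow and $\kappa_{R(\ve)}(\cB)\le1/R(\ve)$. By \eqref{e4.4} and Lemmas~\ref{L:4.4} and~\ref{L:4.5},
\begin{equation}\label{e5.1}
\sum_{\cB\text{ not regular}}\mu^\ve(E_\cB)\to0\quad\text{as }\ve\to0,\text{ uniformly in }u.
\end{equation}

\begin{proposition}\label{P:5.1}
Assume \eqref{e1.2}. Let $\cB_i$ be regular boxes of solutions $u_i$ with viscosities $\ve_i\to0$. Then, along a subsequence, there is $\Lambda_*>0$ such that $\cB_i\in\fB_{\Lambda_*}$ for large $i$, and one of the following holds:
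\begin{enumerate}
\item[(I)] for every $\Lambda>0$, we have $\cB_i\in\fB_\Lambda$ for large $i$;
\item[(II)] for every $\delta>0$, we have $\mu^{\ve_i}(E_{\cB_i}\setminus\cL_\delta(u_i))/\cE(\cB_i)\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We pass to subsequences without relabelling.

\smallskip
\emph{Step 1: The limit is a planar wave.}
We may assume that $\lambda_i$, $\Sigma_i$ and $\bbf_i$ converge, the last in $C^\infty_\loc$. By Lemma~\ref{L:4.1}, each function $\xi\cdot\bbf$ either vanishes identically or has only isolated zeros, and $\bbf$ is a polynomial if $\lambda_i\to0$. Together with \eqref{e4.2}, this gives hypothesis (a) of Theorem~\ref{T:3.1}. Hypothesis (c) follows from regularity and Lemmas~\ref{L:3.1} and~\ref{L:4.3}.

If $|\xi|=1$ and $|\Sigma_i\xi|\le1/2$, then $\|\xi\cdot\bbf_i\|\ge1$ by \eqref{e4.2}. Hence Lemmas~\ref{L:4.1} and~\ref{L:4.3} allow us to apply Lemma~\ref{L:A} on every ball and for every $H$, with constants independent of $i$. It follows that $w_i\to W$ a.e., with values in $[-\infty,\infty]$. Both inequalities in \eqref{e4.3} pass to the limit. The second gives $DF\not\equiv0$, so (b) holds. The first says that
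\begin{equation}\label{e5.2}
|O|\ge|B_1|/2,\qquad\text{where }O:=\{z\in B_1:|W(z)|\le2\}.
\end{equation}
Theorem~\ref{T:3.1} now gives $W=U(\nu\cdot z)$, with $g$, $J$ and $e=\Sigma\nu$ as there. If $J$ is unbounded, then so is $W$. In that case $\lambda_i\to0$, and $g$ is a polynomial.

\smallskip
\emph{Step 2: The wave is not affine.}
Suppose that $g$ is a constant $g_0$. Then $\lambda_i\to0$, $\bbf\cdot\nu\equiv0$ and $W=w_0+g_0\,\nu\cdot z$. Choose $\Theta,\Gamma\in2^\Z$ with
$$
\Theta\ge4|w_0|+2,\qquad g_0\Gamma/\Theta\in(1/2,1].
$$
Consider the box with the same centre as $\cB_i$, amplitude $\Theta\lambda_i$ and width $\Gamma\ell_i$, and mark its data with a prime. It satisfies \eqref{e4.1} for large $i$, because $\cB_i$ is not slow.

Put $A_i=S_i^{-1}S_i'$ and $v_i=(c_i'-c_i)/\lambda_i$, so that $|v_i|\le(\Theta+1)/2$. Then
\begin{gather*}
w_i'(z)=\frac{w_i(A_iz)-v_i}{\Theta},\qquad\Sigma_i'A_i^T=\Gamma\Sigma_i,\\
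A_iA_i^T=\Gamma^2\Sigma_i^T\Sigma_i+\frac{\Gamma^4}{2\Theta}\int_{v_i-\Theta}^{v_i+\Theta}\bbf_i\otimes\bbf_i\,dv .
\end{gather*}
We may assume that $v_i$, $\Sigma_i'$ and $A_i$ converge. The limit $A$ is invertible by (a), and $|A^T\nu|=\Gamma$. So $w_i'$ converges locally in measure to an affine function $W'$ with
$$
|W'(0)|\le3/4,\qquad|\nabla W'|=|\Sigma'\nabla W'|=g_0\Gamma/\Theta\in(1/2,1].
$$
Thus the new box is active for large $i$, which contradicts the maximality of $\cB_i$. We conclude that $g'$ has only isolated zeros. Since $U''=g'(U)g(U)$, the function $U$ is not affine on any interval where it is finite.

\smallskip
\emph{Step 3: Second differences.}
For fixed $j$ and large $i$, the function $G_{2^j\ell_i}/\lambda_i$, written in the variable $z\in B_1$, is
$$
\mathcal G_{j,i}(z)=\Big(2^{-jd}\int_{|h|<2^j}|w_i(z+2\Sigma_i^Th)-2w_i(z+\Sigma_i^Th)+w_i(z)|^2\,dh\Big)^{1/2}.
$$
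Since $\arctan w_i\to\arctan W$ in $L^1_\loc$, we may assume that
$$
w_i(z+n\Sigma_i^Th)\to U(\nu\cdot z+n\,e\cdot h)\qquad\text{for a.e. }(z,h),\quad n=0,1,2 .
$$
By Fatou's lemma and Step~2, $\liminf_i\mathcal G_{0,i}>0$ a.e.\ in $O$. In view of \eqref{e5.2}, condition \eqref{e4.6} holds for large $i$ with $j=0$ and some $\Lambda_*>0$.

Suppose now that $J$ is unbounded. If $g$ has degree one, then $U$ is a constant plus an exponential. Hence $\liminf_i\mathcal G_{j,i}$ grows exponentially in $2^j$, uniformly on $O$, and exceeds $2\Lambda4^j$ for large $j$.

If $g$ has higher degree, then $U$ becomes infinite at a finite point $s_*$. Let $z\in O$, and let $e\cdot h$ lie strictly between $(s_*-\nu\cdot z)/2$ and $s_*-\nu\cdot z$. The limits above are then finite for $n=0,1$ and infinite for $n=2$. So $\mathcal G_{j,i}\to\infty$ a.e.\ in $O$ as soon as $2^j>|s_*|+|\nu|$. In both cases (I) holds.

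\smallskip
\emph{Step 4: The wave is a shock.}
Suppose finally that $J$ is bounded. We first construct exact viscous shocks. Fix $v_0=U(0)$ and set
$$
g_i(v)=g(v_0)-\theta_i+\int_{v_0}^v\bbf_i\cdot\nu\,dv',\qquad\theta_i=\int_J|(\bbf_i-\bbf)\cdot\nu|\,dv .
$$
Then $g_i\le g$ and $g_i\to g$ uniformly on $\bar J$. So the component $J_i$ of $\{g_i>0\}$ containing $v_0$ lies in $J$ and converges to $J$. Let $U_i$ solve
$$
|\Sigma_i\nu|^2U_i'=g_i(U_i),\qquad U_i(0)=v_0 .
$$
The function $W_i=U_i(\nu\cdot z)$ solves the same equation as $w_i$, and $W_i\to W$ in $C^1_\loc$. In the original variables it is a viscous shock $V_i$ of strength $\lambda_i|J_i|$. Its velocity $\sbf_i$ satisfies
$$
\beta_i:=\tau_iS_i^{-1}(1,\sbf_i)=\frac1{|J_i|}\int_{J_i}\bbf_i\,dv=O(1).
$$

Apply \eqref{e3.6} with $\phi=1$ near $\bar J\cup[-3,3]$. It shows that the functions $1_{\{|w_i|\le3\}}|D_iw_i|^2$ are uniformly integrable on $B_1$, and that
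\begin{equation}\label{e5.3}
f_i:=\min\{1,\,|w_i-W_i|+|D_iw_i-D_iW_i|\}\to0\qquad\text{in }L^1_\loc .
\end{equation}
To prove (II) it is therefore enough to show that the set of $z\in B_1$ which do not correspond to $\delta$-layer points has measure tending to zero.

We check Definition~\ref{D:1.2} with $V=V_i$ and $\rho=R\ell_i$. For $z\in B_1$, the ratio $L/\ell_i=|J_i|/|D_iW_i(z)|$ is bounded above and below, independently of $z$ and $i$. Hence (i) holds for large $i$ if $R$ is a sufficiently large constant, and $\min\{1,d_{V_i}\}\le Cf_i$. By \eqref{e5.3}, (ii) holds outside a set of vanishing measure. The integral in (iii), divided by $L^{d+2}/\ve_i$, is at most
$$
C\int_{|\vartheta|\le R^2}\int_{|h|\le R}f_i(z+\vartheta\beta_i+\Sigma_i^Th)\,dh\,d\vartheta .
$$
By Fubini's theorem and \eqref{e5.3}, this function of $z$ tends to zero in $L^1(B_1)$. So (iii) also holds outside a set of vanishing measure.
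\end{proof}

\begin{proof}[Conclusion of the proof of Theorem~\ref{T:1.1}]
Arguing by contradiction, we draw two consequences from Proposition~\ref{P:5.1}. First, there is $\Lambda_0>0$ such that, for small $\ve$, every regular box of every solution belongs to $\fB_{\Lambda_0}$. Second, given $\delta,\gamma,\Lambda>0$, for small $\ve$ every regular box either belongs to $\fB_\Lambda$ or satisfies
$$
\mu^\ve(E_\cB\setminus\cL_\delta(u))\le\gamma\,\cE(\cB).
$$
A regular box has $\mu^\ve(E_\cB)\le C\cE(\cB)$ by \eqref{e4.4}. Hence (C1), \eqref{e5.1} and Lemma~\ref{L:4.6} give
$$
\limsup_{\ve\to0}\ \sup_u\ \mu^\ve(K\setminus\cL_\delta(u))\le C\Lambda^{-2}+C\gamma\Lambda_0^{-2}.
$$
Let $\Lambda\to\infty$ and $\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:1.2}]
Cover $Z^\ve\cap\{\ve|\nabla_xu^\ve|\ge\gamma\}$ by balls of radius $\ve$ whose centres lie in this set and are $\ve$-separated. Around each centre $y_0$, put $w(z)=u^\ve(y_0+\ve z)$. This is the change of variables of Section~\ref{SS:4.1} with $S$ replaced by $\ve I$ and with $\lambda=1$, $c=0$, $\ell=\ve$. Thus $\bbf=\abf$, $\Sigma=P$ and $\cE=\ve^d$. By interior parabolic estimates \cite{LSU}, all derivatives of $w$ are locally bounded, uniformly. In particular each ball has $\mu^\ve$-measure at most $C\ve^d$.

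We claim that there is $R$ such that $\kappa_R\ge1/R$ for all these balls when $\ve$ is small. Otherwise we find a sequence $w_i$ with $\kappa_R\to0$ for every $R$, converging in $C^\infty_\loc$ to a bounded function $W$ with $|\nabla_xW(0)|\ge\gamma$. The vector $\abf(v)$ and the spatial directions span $\R^N$ for each $v$, so Theorem~\ref{T:3.1} applies. Hence $W$ is a viscous shock for unit viscosity. This is impossible, since the centres lie in $Z^\ve$.

The proof of \eqref{e4.5} uses neither \eqref{e1.2} nor the particular form of $S$. Therefore
$$
\mu^\ve(Z^\ve\cap\{\ve|\nabla_xu^\ve|\ge\gamma\})\le CR\sum\ve^d\kappa_R\le C_R\,\omega((2R+2)\ve),
$$
which tends to zero by precompactness. The last assertion follows from
$$
\mu^\ve(K\cap\{\ve|\nabla_xu^\ve|<\gamma\})\le\gamma\int_K|\nabla_xu^\ve|\,dy.\qedhere
$$
\end{proof}

\begin{remark}\label{R:5.1}
The layers may be tilted with respect to the limiting shock. Take $\Abf(u)=(u^2/2,u^3/3)$, and let $\theta$ be a periodic sawtooth function with slopes $\pm1$ and $\theta(0)=0$. The function
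$$
u=-\operatorname{sgn}\big(x_1-\theta(x_2-t/3)\big)
$$
satisfies the Rankine--Hugoniot and Oleinik conditions, and its variation per period is constant in time. The variation of the viscous solutions with the same data does not increase, so it converges to that of $u$. By Reshetnyak's continuity theorem, the directions of $\nabla_xu^\ve$ concentrate at $(-1,\pm1)/\sqrt2$ with respect to the measure $|\nabla_xu^\ve|\,dy$. They do so with respect to $\mu^\ve$ as well, because $\ve|\nabla_xu^\ve|$ is bounded away from the initial time. If the period now tends to zero slowly enough with $\ve$, the same is true, while the limit is the planar shock $-\operatorname{sgn}x_1$.
\end{remark}

\appendix
\section{On velocity averages with degenerate diffusion}\label{S:A}

The following lemma is a variant of the averaging lemmas in \cite{LPT,TT}. We include a proof because its constants must not depend on $\Sigma$.

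\begin{lemma}\label{L:A}
Let $\mathcal O'\Subset\mathcal O\subset\R^N$ be open sets, and let $w$ be a smooth solution of \eqref{e3.1} in $\mathcal O$. Assume that
$$
|\Sigma|\le1,\qquad\|\bbf\|_{C^1[-H,H]}\le C_0,\qquad\int_{\mathcal O}1_{\{|w|\le H\}}|Dw|^2\,dz\le C_0 .
$$
Assume also that, for all $\vartheta>0$ and all unit vectors $\xi$ with $|\Sigma\xi|\le1/2$,
\begin{equation}\label{eA.1}
|\{v\in[-H,H]:|\bbf(v)\cdot\xi|\le\vartheta\}|\le C_0\,\vartheta^{1/k}.
\end{equation}
Let $\phi\in C_c^\infty(-H,H)$ and $\Phi(v)=\int_{-\infty}^v\phi$. Then, for small $\zeta$,
$$
\int_{\mathcal O'}|\Phi(w(z+\zeta))-\Phi(w(z))|\,dz\le C|\zeta|^s,\qquad s=\frac1{2k(N+5)},
$$
where $C$ depends only on $\mathcal O$, $\mathcal O'$, $H$, $C_0$, $k$ and $\phi$.
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(\mathcal O)$ equal $1$ near $\overline{\mathcal O'}$. Put $f=\psi\chi$ and $\bar f=\int f\phi\,dv=\psi\Phi(w)$. By \eqref{e3.3} and \eqref{e3.4}, with $m=|Dw|^2\delta_{v=w}$,
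\begin{equation}\label{eA.2}
\bbf\cdot\nabla f=\po_v(\psi m)+D\cdot Df-2D\cdot(\chi D\psi)+\chi\,(D\cdot D\psi+\bbf\cdot\nabla\psi).
\end{equation}
Let $\Delta_R$ be the Littlewood--Paley projection onto $R/2\le|\xi|\le2R$, with $R$ large, and set $\rho=R^{1/(N+5)}$. Let $\theta$ denote a smooth cutoff function, on $\R$ or $\R^d$, equal to $1$ on $B_1$ and supported in $B_2$.

Let $\Pi$ be the Fourier multiplier with symbol $\theta(\Sigma\xi/\rho)$. For $n\le2$, the operator $D^n\Pi$ is the convolution with a measure of mass at most $C\rho^n$, whatever $\Sigma$ is. Since $D\bar f$ is bounded in $L^2$,
$$
\|\Delta_R(1-\Pi)\bar f\|_{L^2}\le C\rho^{-1}.
$$

On the support of the symbol of $\Delta_R\Pi$ we have $|\Sigma\xi|\le|\xi|/2$. Split $\Delta_R\Pi f$ by means of the symbols $\theta(\rho\,\bbf(v)\cdot\xi/R)$ and $1-\theta(\rho\,\bbf(v)\cdot\xi/R)$. By Plancherel's theorem, the Cauchy--Schwarz inequality and \eqref{eA.1}, the first part contributes at most $C\rho^{-1/2k}$ to $\Delta_R\Pi\bar f$ in $L^2$.

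The second part is obtained from the right-hand side of \eqref{eA.2} by applying $\Pi$, and then $\Delta_R$ composed with the multiplier
$$
\frac{1-\theta(\rho\,\bbf(v)\cdot\xi/R)}{\mathrm i\,\bbf(v)\cdot\xi}.
$$
The kernel of this composition and its derivative in $v$ have $L^1$ norms at most $C\rho^{N+2}/R$ and $C\rho^{N+3}/R$, respectively. To see this, rescale $\xi$ by $R$ and differentiate the symbol $N+1$ times. Integrating by parts in $v$ in the term containing $m$, we find that the second part contributes at most $C\rho^{N+4}/R=C\rho^{-1}$ in $L^1$.

Altogether, $\|\Delta_R\bar f\|_{L^1+L^2}\le CR^{-s}$. By Bernstein's inequality, the difference between $\Delta_R\bar f$ and its translate by $\zeta$ is at most $C\min\{1,R|\zeta|\}R^{-s}$ in the same norm. The low frequencies contribute $C|\zeta|$. Summing over dyadic $R$ completes the proof.
\end{proof}

\end{document}
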